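\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BV}{\mathbb V}
\newcommand{\CB}{\mathcal B}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\by}{\mathbf y}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\wT}{\widetilde T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
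\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\title{Simple spectrum and monodromy of Bethe subalgebras in Yangians of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fg$ be any simple Lie algebra and $V$ a finite-dimensional $Y(\fg)$-module with irreducible tensor square. We prove that every Bethe subalgebra $B(C)$, with $C$ in the maximal torus, has a cyclic vector in the space of vectors of $V$ which are singular for the centralizer of $C$. We deduce that over the compact torus all limit Bethe subalgebras have simple spectrum on every tensor product of Kirillov--Reshetikhin modules with imaginary spectral parameters. The eigenlines form a normal affine crystal, and their monodromy is generated by partial Sch\"utzenberger involutions. In all classical types this crystal is the tensor product of Kirillov--Reshetikhin crystals.
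\end{abstract}
\maketitle

\section{Introduction}

\subsection{Spectra of Bethe subalgebras.}
Let $\fg$ be a complex simple Lie algebra, $G$ the simply connected group, $T\subset G$ a maximal torus and $T_c$ its compact form. For $C\in T$, the transfer matrices of the XXX spin chain with twist $C$ generate a commutative subalgebra $B(C)$ of the Yangian $Y(\fg)$, called the Bethe subalgebra. Ilin and Rybnikov \cite{IR1} classified the degenerations of this family for $\mathfrak{gl}_n$ and proposed a wonderful model $M_\fg$ as the parameter space for general $\fg$. Their intended application is spectral. Over the real locus of $M_\fg$ the spectrum should be simple. The eigenlines in a Kirillov--Reshetikhin (KR) module should then form a covering, whose fiber is the KR crystal and whose monodromy is combinatorial. More precise conjectures appear in \cite{KMR} and \cite[Section 1.8]{IR3}.

All of this depends on a multiplicity one theorem which must hold for \emph{every} value of the parameter. As far as we know, the published theorems of this kind concern type $A$. Here we prove one in all types.

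\subsection{Cyclicity, simple spectrum and crystals.}
Let $\fz_C\subset\fg$ be the centralizer of $C$ and $\fn_C=\fz_C\cap\fn_+$. Let $\wT\to T$ be the minimal wonderful blow-up of the arrangement of root hypertori. Its quotient by the center of $G$ is the part of $M_\fg$ lying over the torus. The closure $\wT_c\subset\wT$ of $T_c^{reg}$ is the compact real locus. A finite-dimensional $Y(\fg)$-module $V$ is called \emph{real} if $V\otimes V$ is irreducible.

\medskip
\noindent{\bf Main Theorem.} \emph{Let $\fg$ be any simple Lie algebra.}
\begin{enumerate}
\item \emph{Let $V$ be real. Then $B(C)$ has a cyclic vector in $V^{\fn_C}$ for every $C\in T$, and the limit subalgebra $B(x)$ has a cyclic vector in $V$ for every $x\in\wT$.}
\item \emph{Let $V$ be a tensor product of KR modules with purely imaginary spectral parameters, not necessarily distinct. Then $B(x)$ has simple spectrum on $V$ for every $x\in\wT_c$.}
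\item \emph{For such $V$ the eigenlines form a normal $\hat\fg$-crystal, the tensor product of the crystals of the factors. Their monodromy over $\wT_c$ is generated by the partial Sch\"utzenberger involutions. If $\fg$ is classical, the crystals of the factors are the KR crystals.}
\end{enumerate}

For example, consider the periodic homogeneous XXX chain of any type and length, with any KR module at each site. The theorem implies that the joint eigenspaces of its transfer matrices are irreducible $\fg$-modules.

Two parts of the conjectures in \cite{IR3} about spectra are not proved here. We do not treat the points of $M_\fg$ over the boundary of the toric variety; none of them lies in the compact real locus. For exceptional $\fg$ we compare our crystals with crystal bases of quantum affine modules only at cominuscule nodes.

\subsection{Earlier work.}
For chains of vector representations of $\mathfrak{gl}_n$, cyclicity was proved by Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2}; see also \cite{CLV}. Generic tame $Y(\mathfrak{gl}_n)$-modules are treated in \cite{IMR}. The crystal and the monodromy in type $A$ are due to Krylov, Mashanova-Golikova and Rybnikov \cite{KMR}. Both papers use the evaluation homomorphism to pass to the Gaudin model, for which the corresponding results hold in all types \cite{FFRy,Ry,HKRW}. No such homomorphism exists outside type $A$. Theorem~\ref{A} below also establishes, for real modules, the perfect integrability conjectured by Lu \cite{Lu}.

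\subsection{Plan of the proof.}
We tensor $V$ with a large family of highest weight modules, one of which has a trivial quotient. A weight space of the product is then a Cohen--Macaulay sheaf on the total spectrum $\Sigma$ of the family. We show that this sheaf has rank one, and that $\Sigma$ is smooth at the points coming from $V$. The sheaf is therefore invertible at these points, which gives cyclicity. This scheme is modelled on the role played by monodromy-free opers in \cite{FG,FFRy} and by spaces of quasi-exponentials in \cite{MTV2}.

The source of smoothness is Proposition~\ref{grK}. Filter the Grothendieck ring by the order of the pole of the $R$-matrix with $V$. If $V$ is real, the associated graded ring is isomorphic to the Grothendieck ring localized at $[V]$, so it is regular. The proof uses the technique of renormalized $R$-matrices from \cite{KKKO,KKOP1}; compare the localizations in \cite{KKOP2}.

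\subsection{Organization of the paper.}
Section 2 introduces transfer matrices and Baxter operators. Sections 3, 4 and 5 deal with real modules, unitary modules and limit subalgebras. The theorems are stated in Section 6 and proved in Section 7.

\section{Yangians and Bethe subalgebras}

\subsection{Definitions.}\label{facts}
Let $\alpha_i,\omega_i$ ($i\in I$) be the simple roots and fundamental weights. Put $b_{ij}=(\alpha_i,\alpha_j)$, normalized so that the $d_i=b_{ii}/2$ are coprime integers. We take $Y(\fg)$ with $\hbar=2$, so that all spectral shifts are integers. Its Drinfeld currents are $x_i^\pm(u),\xi_i(u)$. The coefficients of the $\xi_i(u)$ generate the Cartan subalgebra $H$. The automorphism $\tau_a$ replaces $u$ by $u-a$, and $W(a)=\tau_a^*W$. Modulo terms whose second factor has positive weight,
\begin{equation}\label{cop}
\Delta x_i^-(u)\equiv x_i^-(u)\otimes\xi_i(u)+1\otimes x_i^-(u).
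\end{equation}

An $\ell$-weight is an $I$-tuple of eigenvalues of the $\xi_i(u)$. Let $\Psi_{i,a}$ be the tuple with $u-a$ in position $i$ and $1$ elsewhere, and put
$$Y_{i,a}=\frac{\Psi_{i,a-d_i}}{\Psi_{i,a+d_i}},\qquad A_{i,a}=\prod_j\frac{\Psi_{j,a-b_{ij}}}{\Psi_{j,a+b_{ij}}}.$$
Thus $A_{i,a}$ is $Y_{i,a-d_i}Y_{i,a+d_i}$ divided by variables $Y_{j,a+n}$ with $j\neq i$ and $|n|<d_i$. We write $m_W$ for the highest $\ell$-weight of a highest weight module $W$, and $L(m)$ for the simple module of highest $\ell$-weight $m$. The KR modules are the shifts of $W_{i,k}=L(\Psi_{i,-kd_i}/\Psi_{i,kd_i})$. We put $V_i=W_{i,1}$.

We use three standard facts. Results on $q$-characters of quantum affine algebras apply to Yangians by \cite{GTL}.

(a) \cite{FR,HZ,GW} The $q$-character $\ch$ is an injective ring homomorphism on the Grothendieck ring of the category $\mathcal O$. For a highest weight module $W\in\mathcal O$, the ratio $\ch W/m_W$ is a power series in the $A_{j,a}^{-1}$. The current $x_j^-(u)$ is rational on each weight space of $W$, and it has a pole at $a$ only if $A_{j,a}^{-1}$ occurs in this series.

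(b) \cite{FR,FM} The $q$-characters of finite-dimensional modules are polynomials in the $T_{i,a}=\ch V_i(a)$. For each fixed $i$ they are also polynomials in the $Y_{i,a}(1+A_{i,a+d_i}^{-1})$ and the $Y_{j,a}^{\pm1}$, $j\ne i$. Moreover
\begin{equation}\label{tri}
T_{i,0}=Y_{i,0}(1+A_{i,d_i}^{-1}G_i),
\end{equation}
where $G_i$ is a polynomial with constant term $1$ in the $A_{j,n+d_j}^{-1}$, $n\in\BZ_{>0}$.

(c) \cite{HZ} Let $\br=(r_i)$ and $\bs=(s_i)$ be tuples of monic polynomials with $\deg r_i=\deg s_i$. The standard module $W(\br,\bs)=L(\br)\otimes L(\bs^{-1})$ is a highest weight $Y(\fg)$-module in $\mathcal O$, of highest $\ell$-weight $\br/\bs$. Its underlying space does not depend on $\br$, and the action is polynomial in $\br$. On its highest vector, $s_i(u)x_i^-(u)$ is polynomial in $u$. We have
$$\ch W(\br,\bs)=\frac\br\bs\prod_i\prod_{s_i(b)=0}\chi_{i,b},$$
where $\chi_{i,b}=1+A_{i,b}^{-1}(1+\cdots)$ is a power series in the $A_{j,b+n}^{-1}$, $n\in\BZ$, depending only on $i$ and $b$.

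\subsection{The $R$-matrix.}
The universal $R$-matrix \cite{Dr,GTLW} is the unique series $\CR(u)\in1+u^{-1}Y(\fg)^{\otimes2}[[u^{-1}]]$ such that
$$\CR(u)\,(\tau_u\otimes1)\Delta(y)=(\tau_u\otimes1)\Delta^{op}(y)\,\CR(u),$$
$(\Delta\otimes1)\CR=\CR_{13}\CR_{23}$ and $(1\otimes\Delta)\CR=\CR_{13}\CR_{12}$. It satisfies $\CR(u)^{-1}=\CR_{21}(-u)$ and $(\tau_a\otimes\tau_b)\CR(u)=\CR(u+a-b)$. It factors as $\CR^+\CR^0\CR^-$, where $\CR^0$ has coefficients in $H\otimes H$ and the first tensor factor of $\CR^\pm-1$ has weights of sign $\pm$. Let $R_{W,U}(u)$ denote its action on a product of highest weight modules, normalized to fix the product of the highest vectors.

\begin{lem}\label{poles}
Let $W\in\mathcal O$ be a highest weight module and $U$ a nonzero quotient of $W(\br,\bs)$. Suppose that $r_j(u_0+a)\ne0$ for every $A_{j,a}^{-1}$ occurring in $\ch W/m_W$. Then $W(u_0)\otimes U$ is a highest weight module. On each weight space $R_{W,U}$ is rational, and regular at $u_0$, jointly in $u$ and in any parameters on which $W$ and $U$ depend polynomially.
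\end{lem}
\begin{proof}
Let $v$ be the highest vector of $U$. By \eqref{cop}, for a polynomial $f$ and $w\in W(u_0)$,
$$\Res_z\, f(z)s_j(z)x_j^-(z)(w\otimes v)=\big(\Res_z\, f(z)r_j(z)x_j^-(z)w\big)\otimes v,$$
where $\Res_z$ is the coefficient of $z^{-1}$. Since $r_j$ is coprime to the denominator of $x_j^-(z)w$, every coefficient of $x_j^-(z)w$ arises on the right. So the highest vector generates $W(u_0)\otimes v$. This subspace generates $W(u_0)\otimes U$, because $v$ generates $U$ and the antipode is invertible.

Choose $y_n\in Y(\fg)$ which carry the highest vector to a basis of a given weight space. They do so for nearby values of the parameters as well. The intertwining relation then expresses $R_{W,U}$ as a polynomial matrix times the inverse of a polynomial matrix which is invertible at $u_0$.
\end{proof}

For an $\ell$-weight $m$ put $\rho_m(u)=(m\otimes1)\CR^0(u)\in H[[u^{-1}]]$. This is multiplicative in $m$, and
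\begin{equation}\label{rho}
\rho_{A_{j,a}}(u)=\xi_j(u+a).
\end{equation}
Indeed, apply the intertwining relation for $\Res_z s_j(z)x_j^-(z)$ to the highest vector $w\otimes v$ of $V_j(u)\otimes W(\br,\bs)$. It shows that the diagonal entry of the normalized $R$-matrix at $x_{j,0}^-w\otimes v$ is $(s_j/r_j)(u+d_j)$.

\subsection{Transfer matrices.}
The algebra $B(C)$ is generated by the coefficients of the series $t_W(u)=\tr_W((C\otimes1)\CR(u))$ for finite-dimensional $W$. It commutes with $\fz_C$. The map $W\mapsto t_W$ is a ring homomorphism. Let $\pi:Y(\fg)^\fh\to H$ be the Harish-Chandra homomorphism, which gives the action on highest vectors. The factorization of $\CR$ yields, as in \cite{FR},
\begin{equation}\label{HC}
\pi(t_W(u))=\sum_m\dim W_m\;C^{\wt m}\rho_m(u).
\end{equation}

Let $V=L(\Phi)$ be finite-dimensional and $\BV=V\otimes W(\br,\bs)$. Let $\BV_\beta$ be the weight space lying $\beta=\sum\beta_j\alpha_j$ below the highest weight. For a highest weight module $W$, let $\bar t_W(u)$ be the trace over $W$ of $C^{-\wt m_W}(C\otimes1)R_{W,W(\br,\bs)}(u)R_{W,V}(u)$, acting on $\BV_\beta$. It differs from $t_W(u)$ by a scalar series. Put
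$$\kappa_j(u)=C^{\alpha_j}\,\Phi_j(u)\,r_j(u)/s_j(u).$$
Given a tuple $Q=(Q_j)$, let $m[Q](u)$ be the result of substituting $Q_j(u+a)$ for $\Psi_{j,a}$ in a monomial $m$. The next statement is a Yangian version of the theorem of Frenkel and Hernandez \cite{FH}.

\begin{prop}\label{baxter}
For $C\in T^{reg}$ there are monic polynomials $Q_j(u)$ of degree $\beta_j$, with coefficients in $\End\BV_\beta$, having the following properties.
\begin{enumerate}
\item Their coefficients are polynomials in those of the $t_W(u)$, over the ring of regular functions of $(C,\br)$, $C\in T^{reg}$.
\item The series $t_W(u)$ acts as the image of $\pi(t_W(u))$ under the homomorphism $\iota_Q:\xi_i(u)\mapsto(\Phi_ir_i/s_i)(u)\,A_{i,0}[Q](u)$. That is, for simple finite-dimensional $W$,
\begin{equation}\label{TQ}
\bar t_W(u)=\sum_{m=m_W\prod A_{j,a}^{-1}}\dim W_m\;m[Q](u)\prod\kappa_j(u+a)^{-1}.
\end{equation}
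\item The $Q_j$ have limits when all $C^{\alpha_i}\to0$. The joint generalized eigenspaces of the limits are the $\ell$-weight spaces. The eigenvalue $Q$ corresponds to the $\ell$-weight $\Phi\br\bs^{-1}\prod_j\prod_{Q_j(a)=0}A_{j,a}^{-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the equations
\begin{equation}\label{inv}
t_{V_i}(u)=T_{i,0}\big|_{Y_{j,a}\mapsto C^{\omega_j}\by_j(u+a)}\qquad(i\in I)
\end{equation}
for $\by_j\in1+u^{-1}B(C)[[u^{-1}]]$. At each order in $u^{-1}$ they form a linear system whose matrix is the Jacobian of the $\fg$-characters of the $V_i$. Its determinant is the Weyl denominator, so the solution exists and is unique. By \eqref{HC}, $\pi(\by_j)=y_j:=\rho_{Y_{j,0}}$. The coefficients of $u^{-1}$ in $\by_j$ and $y_j$ lie in $\fh$, so they agree.

Divide \eqref{inv} by the highest or the lowest weight of $V_i$, evaluated at $C$. This shows that the coefficients of $\by_j$ are rational in the $q_i=C^{-\alpha_i}$, and regular both at $q=0$ and at $q=\infty$. At $q=\infty$ the left side becomes the diagonal entry of $\CR$ at the lowest vector of $V_i$, which has coefficients in $H$. So $\by_j=y_j$ there.

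Let $y_j^0$ be the eigenvalue of $y_j$ on the highest vector of $\BV$. On $\BV_\beta$ there is a unique series $Q_j=u^{\beta_j}(1+O(u^{-1}))$ with
$$\by_j(u)=y_j^0(u)\,Q_j(u-d_j)/Q_j(u+d_j).$$
All assertions follow from \eqref{rho} and \eqref{HC} once we know that $Q_j$ is a polynomial.

Define $t_W$ for all $W\in\mathcal O$, treating $C$ formally. For a highest weight module it is $C^{\wt m_W}$ times an invertible power series in $q$. So $\ch W\mapsto t_W$ extends to ratios of such characters, in particular to
$$\Psi_{j,a}/\Psi_{j,b}=\ch W(\Psi_{j,a},\Psi_{j,b})/\ch W(\Psi_{j,b},\Psi_{j,b}).$$
The images of the $Y_{j,a}$ solve \eqref{inv}, so they are the expansions of $C^{\omega_j}\by_j(u+a)$ at $q=0$. Write $\bar t_a=\bar t_{W(\Psi_{j,a},\Psi_{j,0})}$. We obtain
$$Q_j(u+a)=\bar t_0(u)^{-1}\,\bar t_a(u)\,Q_j(u)$$
for $a\in2d_j\BZ$. It holds for all $a$, since each coefficient in $q$ and $u$ is polynomial in $a$. By Lemma~\ref{poles}, each $q$-coefficient of $\bar t_a(u)$ is rational in $(u,a)$ and is regular whenever $u$ avoids a certain countable set. Hence it is polynomial in $a$. So each $q$-coefficient of $Q_j(u+a)$ is killed by a power of $\partial_a$, and $Q_j$ contains no negative powers of $u$.
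\end{proof}

The following lemma will let us pass to non-regular $C$.

\begin{lem}\label{miura}
For any $C\in T$, the algebra $B(C)$ contains the center of $U(\fz_C)$. If $\mu$ is dominant integral for $\fz_C$, then $\pi$ maps $B(C)$ onto $H/(h-\mu(h):h\in\fh)$.
\end{lem}
\begin{proof}
Use the filtration of $Y(\fg)$ whose associated graded algebra is $U(\fg[t])$. By \cite[Theorem A]{IR2}, $\gr B(C)$ is the universal Gaudin subalgebra of $U(\fz_C[t])$. Its part of degree $0$ is the center of $U(\fz_C)$, which gives the first claim.

Identify characters of $\fh[t]$ with series $\lambda(u)\in u^{-1}\fh^*[[u^{-1}]]$. By \cite{FFRe}, the Harish-Chandra image of the Gaudin subalgebra consists of the functions of the oper $\partial_u+p_{-1}-\lambda(u)$ for the Langlands dual of $\fz_C$. Restrict them to $\lambda=\mu/u+O(u^{-2})$. By the graded Nakayama lemma, it suffices to show that no nonzero tangent vector $cu^{-m-1}$ at $\mu/u$, with $c\in\fh^*$ and $m\ge1$, is an infinitesimal gauge transformation. By homogeneity, the contrary would mean
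$$cu^{-m-1}=\Big[\partial_u+p_{-1}-\mu/u,\ \sum_{\alpha}n_\alpha u^{-m-\mathrm{ht}\,\alpha^\vee}\Big],$$
where $\alpha$ runs over the positive roots of $\fz_C$ and $n_\alpha$ has weight $\alpha^\vee$. A nonzero $n_\alpha$ of maximal height would satisfy $(m+\mathrm{ht}\,\alpha^\vee+\langle\mu,\alpha^\vee\rangle)n_\alpha=0$, which is impossible.
\end{proof}

\section{Real modules and the Grothendieck ring}\label{real}

\subsection{The filtration by pole order.}
In this section $V=L(\Phi)$ is real, possibly trivial, and $m_V=\Phi$ is a monomial in the $Y_{i,m}$, $m\in\BZ$. By Schur's lemma the leading coefficient of $R_{V,V}(u)$ at $u=0$ is a multiple of the flip $\sP$. By the normalization, $R_{V,V}(0)=\sP$.

Fix $M$ so large that $m_V$ and $m_{V^*}$ involve only the variables $Y_{i,m}$ with $|m|\le M$. We call these variables \emph{inner} and denote their number by $N$. Let
$$\CK=\BC[T_{i,m}:|m|\le M].$$
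This polynomial ring has as a basis the $[W]=\ch W$, for the simple $W$ such that $m_W$ is a monomial in inner variables; cf.\ \cite{HL}. Below, simple modules are taken from this set.

Let $\Gamma$ be the group generated by the inner variables and the \emph{outer} variables $Y_{i,m}$, $M<m\le M'$. We take $M'$ so large that $\Gamma$ contains every $A_{j,n}$ occurring in the generators of $\CK$. By triangularity, the $A_{j,n}$ lying in $\Gamma$ are part of a basis of $\Gamma$. Fix a homomorphism $\nu:\Gamma\to\BZ$ with $\nu(A_{j,n})=\ord_n\Phi_j$. It defines a grading on $\BC[\Gamma]$. For simple $W$ put
$$v(W)=\nu(m_W)+\ord_0R_{W,V},\qquad v'(W)=-\nu(m_W)+\ord_0R_{W,V}^{-1},$$
and $\mathfrak d(W)=-v(W)-v'(W)$. Both orders are at most $0$. So $\mathfrak d(W)\ge0$, and $\mathfrak d(W)=0$ implies $v(W)=\nu(m_W)$.

Let $L$ be a composition factor of $W_1\otimes W_2$. By \eqref{rho}, the operator $u^{\nu(m_{W_1}m_{W_2})}R_{W_1,V}R_{W_2,V}$ induces $u^{\nu(m_L)}R_{L,V}$ on $L\otimes V$, up to a scalar function which is a unit at $0$. Hence
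\begin{equation}\label{sub}
v(L)\ge v(W_1)+v(W_2),\qquad v'(L)\ge v'(W_1)+v'(W_2).
\end{equation}
The first inequality is strict exactly when the product of the two leading coefficients induces zero on $L\otimes V$, and similarly for the second. So the spans of $\{[W]:v(W)\ge n\}$ form a descending ring filtration of $\CK$. For nonzero $f\in\CK$ we write $v(f)$ for its level and $\bar f\in\gr\CK$ for its symbol.

\begin{prop}\label{grK}
\begin{enumerate}
\item If $k\ge\mathfrak d(W)$, all composition factors of $W\otimes V^{\otimes k}$ have $\mathfrak d=0$.
\item There is a ring isomorphism $\gr\CK\simeq\CK[[V]^{-1}]$. In particular, $\Spec\gr\CK$ is smooth and irreducible of dimension $N$.
\item Every monomial $m$ of $[W]$ has $\nu(m)\ge v(W)$. The resulting graded homomorphism $\phi:\gr\CK\to\BC[\Gamma]$ is injective, and the outer variables are algebraically independent over its image. It sends the symbols of $[V]$ and $[V^*]$ to $m_V$ and $m_V^{-1}$.
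\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathsf r,\mathsf r'$ be the leading coefficients of $R_{W,V}$ and $R_{W,V}^{-1}$ at $0$. Then $\ker\mathsf r$ is a submodule of $W\otimes V$. On $(W\otimes V)\otimes V$, the leading coefficients of the $R$-matrix and of its inverse are
$$\mathsf r_{13}\sP_{23}=\sP_{23}\mathsf r_{12},\qquad \sP_{23}\mathsf r'_{13}=\mathsf r'_{12}\sP_{23}.$$
The first vanishes on $\ker\mathsf r\otimes V$. If $\mathfrak d(W)>0$ then $\mathsf r\mathsf r'=0$, so the second induces zero on the quotient by $\ker\mathsf r\otimes V$. In that case one of the inequalities \eqref{sub} is strict for each composition factor $L$ of $W\otimes V$, and $\mathfrak d(L)<\mathfrak d(W)$. If $\mathfrak d(W)=0$, then $\mathfrak d(L)=0$ by \eqref{sub}. This proves (1).

Now take $W=V^*$. Applying the antipode to the first factor of $\CR$ gives $\CR^{-1}$. So $\mathsf r$ is proportional to the partial transpose of $\sP$, that is, to $f\otimes w\mapsto f(w)\sum e^a\otimes e_a$. Hence $\sP_{23}\mathsf r_{12}$ induces a nonzero scalar on the quotient $\BC\otimes V$ of $V^*\otimes V\otimes V$. As before, it vanishes on the kernel of this quotient map. Thus $\overline{[V^*]}\cdot\overline{[V]}=1$ in $\gr\CK$.

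Let $\CK_V$ be the span of the $[W]$ with $\mathfrak d(W)=0$. By \eqref{sub} it is a subring of $\CK$, graded by $v$. So it is also a subring of $\gr\CK$. By (1), every element of either ring falls into $\CK_V$ after multiplication by a power of $[V]$. Since $\overline{[V]}$ is invertible, $\gr\CK=\CK_V[[V]^{-1}]=\CK[[V]^{-1}]$. This proves (2).

The diagonal entry of $u^{\nu(m_W)-v(W)}R_{W,V}(u)$ at the highest vector of $V$ is an operator on $W$ which is regular at $0$. By \eqref{rho} its eigenvalues have orders $\nu(m)-v(W)$, so these numbers are nonnegative. If $\mathfrak d(W)=0$, then $\phi(\overline{[W]})$ is $m_W$ plus monomials of lower weight. So the products of these elements with monomials in the outer variables are linearly independent. Localization gives injectivity and algebraic independence. Finally, $\phi(\overline{[V]})$ is invertible and contains $m_V$, so it equals $m_V$.
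\end{proof}

\begin{prop}\label{jac}
Let $\theta:\CK\to\BC((\ve))$ be a homomorphism such that $\ord\theta([W])\ge v(W)$ for all simple $W$. Then there are simple modules $W_1,\dots,W_N$ with
$$\ord\theta\Big(\det\frac{\partial[W_a]}{\partial Y_b}\Big)=\sum_av(W_a)-\sum_b\nu(Y_b),$$
where $Y_b$ runs over the inner variables.
\end{prop}
\begin{proof}
Denote the determinant by $D$. By \eqref{tri} the matrix $(\partial T_a/\partial Y_b)$ is unitriangular. So $D=\det(\partial[W_a]/\partial T_b)$, and $D$ does lie in $\CK$.

Let $\mathsf R\subset\CK[\ve^{\pm1}]$ be the Rees algebra, spanned over $\BC[\ve]$ by the $\ve^{-v(W)}[W]$. Then $\theta$ maps $\mathsf R$ to $\BC[[\ve]]$, and defines a closed point $p$ of $\Spec\mathsf R/\ve\mathsf R=\Spec\gr\CK$. Choose $W_a$ whose symbols are \'etale coordinates at $p$. Let $z_a$ be $\ve^{-v(W_a)}[W_a]$ minus its value at $p$. Each $\mathsf R/\ve^n\mathsf R$ is flat and finitely generated over $\BC[\ve]/\ve^n$, with smooth fiber. So the completion of $\mathsf R$ at $p$ is $\hat{\mathsf R}=\BC[[\ve,z_1,\dots,z_N]]$, and $\theta$ extends to it.

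By the chain rule $D$ is invertible in $\hat{\mathsf R}[\ve^{-1}]$. Hence $D$ is $\ve^c$ times a unit of $\hat{\mathsf R}$, and $\ord\theta(D)=c$. The domain $\gr\CK$ embeds in $\hat{\mathsf R}/\ve\hat{\mathsf R}$, so $c=v(D)$. By Proposition~\ref{grK}(3), $v(D)$ is the lowest degree of $D$ in $\BC[\Gamma]$. The same proposition shows that the $\phi(\overline{[W_a]})$ are algebraically independent over the outer variables. Their Jacobian is therefore nonzero. It is the lowest component of $D$, and it has the stated degree.
\end{proof}

\section{Unitary modules}

\subsection{The involution.}
We use Drinfeld's generators $x,J(x)$, $x\in\fg$. They satisfy $\tau_aJ(x)=J(x)+ax$, and $\Delta J(x)-J(x)\otimes1-1\otimes J(x)$ is a real multiple of $[x\otimes1,\Omega]$, where $\Omega$ is the Casimir tensor. Let $\Omega_\alpha=x_\alpha^+x_\alpha^-+x_\alpha^-x_\alpha^+$, with $(x_\alpha^+,x_\alpha^-)=1$. The two presentations are related by
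$$J(\xi_{j,0})=\xi_{j,1}-\xi_{j,0}^2+\tfrac12\sum_{\alpha>0}(\alpha,\alpha_j)\Omega_\alpha.$$
It follows that for $h\in\fh$ the element $J(h)$ acts on the highest vector of $W_{i,k}(z)$ as $(z+z_0)h$, with $z_0$ depending only on $\fg$. We replace $J(x)$ by $J(x)-z_0x$.

Let $*$ be the antilinear anti-involution of $\fg$ exchanging $x_\alpha^\pm$. The defining relations allow us to extend it to $Y(\fg)$ by $J(x)^*=-J(x^*)$. It commutes with $\Delta$. So the Hermitian dual $V\mapsto V^\dagger$ preserves tensor products, and $V(z)^\dagger=V^\dagger(-\bar z)$. We call $V$ \emph{unitary} if it has an invariant positive definite Hermitian form. The modules $W_{i,k}(z)$ are the only simple modules of highest weight $k\omega_i$ in which $k\omega_i-\alpha_i$ has multiplicity one. Comparing the eigenvalues of $J(h)$ on highest vectors gives $W_{i,k}^\dagger\simeq W_{i,k}$.

By uniqueness, $*\otimes*$ sends $\CR(u)$ to $\CR(-u)^{-1}$. For $C\in T_c$ this gives $t_W(u)^*=t_{(W^\dagger)^*}(-u)$, so
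\begin{equation}\label{star}
B(C)^*=B(C)\qquad(C\in T_c).
\end{equation}

\begin{prop}\label{unitary}
The class of real unitary modules is closed under tensor products and imaginary shifts. It contains all the $W_{i,k}$.
\end{prop}
\begin{proof}
Shifts are clear. Let $V_1,V_2$ be real and unitary. For generic $z\in\ii\BR$ the module $V_1(z)\otimes V_2$ is unitary and of highest weight, hence simple. So $R_{V_1,V_2}(z)$ is an isometry, and by rationality it is regular and invertible at $0$. The normalized $R$-matrix of $U=V_1\otimes V_2$ with itself is a product of four $R$-matrices, and its value at $0$ is therefore the flip. The same then holds for $U\otimes U$. An $R$-matrix preserves $U'\otimes(U\otimes U)$ for every submodule $U'\subset U\otimes U$, whereas the flip does so only if $U'$ is zero or everything. Thus $U$ is real.

For KR modules we imitate the complementary series argument for Speh representations, cf.\ \cite{Ta}. Let $W=W_{i,k}$ and $E_t=W(t)\otimes W(-t)$, $t\in\BR$. The module $W$ is a subquotient of a product of modules $V_i(m)$ with $m\ge(1-k)d_i$. By \eqref{tri}, each $A_{i,a}^{-1}$ in $\ch W/m_W$ has $a\ge(2-k)d_i$. By Lemma~\ref{poles}, both $E_t$ and $E_t^\dagger=E_{-t}$ are highest weight modules for $|t|<d_i$. So $E_t$ is simple for these $t$. In particular $W$ is real.

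Suppose that $W$ is unitary. The form $\langle x,\sP R_{W,W}(2t)y\rangle$ on $E_t$ is invariant and nondegenerate for $|t|<d_i$. It is Hermitian by Schur's lemma. It is positive at $t=0$, hence for all these $t$. In orthonormal bases, each $y\in Y(\fg)$ stays bounded as $t\to d_i$, because $\tr(yy^*)$ is polynomial in $t$. A subsequence therefore converges to a unitary module with the same traces as $E_{d_i}$. So the composition factors of $E_{d_i}$ are unitary. By the $T$-system \cite{N,He}, $E_{d_i}$ has two composition factors. One is $W_{i,k+1}\otimes W_{i,k-1}$. For $k=1$ the other is $\bigotimes_jW_{j,-b_{ij}/d_j}$, over the neighbors $j$ of $i$. If a product of Hermitian forms is definite, so is each factor. Thus unitarity passes from $W_{i,k}$ to $W_{i,k+1}$, and from $V_i$ to $V_j$ whenever $j$ is a neighbor of $i$ with $d_j\ge d_i$.

It remains to find one short node $i$ with $V_i$ unitary. Outside type $E_8$ there is a short node with $V_i$ irreducible over $\fg$, and then the invariant form is definite. In type $E_8$ take $V_i=\fg\oplus\BC\mathbf1$. Here $J(x)y=(x,y)\mathbf1$ and $J(x)\mathbf1=cx$, with $c<0$ \cite[Theorem 8]{Dr}. Explicitly, contracting the relation $[\xi_{j,1},\xi_{l,1}]=0$ on $\fh\subset V_i$ gives
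$$56c=\sum_{\alpha,\gamma>0}\big((\alpha,\gamma)^3-4(\alpha,\gamma)\big)=-6720.$$
The positive form with $\langle y,y'\rangle=(y,y'^*)$ and $\langle\mathbf1,\mathbf1\rangle=-c$ is invariant.
\end{proof}

\section{Limit subalgebras}

\subsection{Shift of argument subalgebras.}
For a reductive subalgebra $\fz\supset\fh$, let $\tilde\fh_\fz\to\fh$ be the minimal De Concini--Procesi model of its root arrangement. Let $\CM_\fz$ be the fiber over $0$. Near the fiber over $C$, the map $\chi\mapsto Ce^\chi$ identifies $\wT$ with $\tilde\fh_{\fz_C}$. So the points of $\wT$ are the pairs $(C,X)$ with $X\in\CM_{\fz_C}$.

We recall the following from \cite{Sh} and \cite[Sections 10, 11]{HKRW}. The shift of argument subalgebras extend to families $F(X)\subset S(\fz)$ and $\hat F(X)\subset U(\fz)$ over $\CM_\fz$, with $\gr\hat F(X)=F(X)$. Let $P_l$ be the basic invariants of $\fz$. The algebra $F(X)$ contains them, and it is free on generators of degrees $1,\dots,\deg P_l$, taken over all $l$. If $\fz$ is simple, a point $X$ consists of a line $\BC\chi_0\subset\fh$ and a point $X'\in\CM_\fl$, where $\fl$ is the centralizer of $\chi_0$. In this case $F(X)=F(\chi_0)F(X')$. Finally, $\hat F(X)$ has a cyclic vector in each simple finite-dimensional $\fz$-module.

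Filter $Y(\fg)$ by finite-dimensional spaces $Y_m$, so that $\gr Y(\fg)$ is the ring of functions of $g(u)\in G_1[[u^{-1}]]$. By \cite[Theorems A and B]{IR2}, $\gr B(C)$ is generated by the coefficients of the characters of $G$ evaluated at $Cg(u)$, and for very general $\chi\in\fh$ we have
\begin{equation}\label{ray}
\lim_{\ve\to0}B(Ce^{\ve\chi})=B(C)\hat F(\chi),\qquad \hat F(\chi)\subset U(\fz_C).
\end{equation}
We need \eqref{ray} for all ways of approaching $C$.

\begin{prop}\label{limit}
For each $m$, the spaces $B(C)\cap Y_m$, $C\in T^{reg}$, extend to a vector bundle over $\wT$. The resulting limit subalgebra at $x=(C,X)$ is $B(x)=B(C)\hat F(X)$.
\end{prop}
\begin{proof}
Let $\mathcal P_\fz$ be the graded ring of polynomial functions of $x(u)=\sum_{k\ge1}x_ku^{-k}$, $x_k\in\fz$. It contains $S(\fz)$ as the functions of $x_1$. Let $E_\fz(\chi)\subset\mathcal P_\fz$ be generated by the coefficients of the $P_l(\chi+x(u))$. We claim that each element of $F(X)$ is the value at $(0,X)$ of a holomorphic germ on $\tilde\fh_\fz$ whose values over regular $\chi$ lie in $E_\fz(\chi)$.

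We use induction on the semisimple rank, and may assume that $\fz$ is simple. Write $\chi=\ve\chi'$, with $\chi'$ near $\chi_0$ in an affine hyperplane. Conjugating order by order, we bring $\chi'+x(u)$ to the form $\chi'+x'(u)$ with $x'_k\in\fl$. Here $x'$ is holomorphic in $\chi'$, and $x'_1$ is the projection of $x_1$. This maps $E_\fl(\chi')$ into $E_\fz(\chi')$. By induction, each element of $F(X')$ is the value of a germ $f(\chi';x_1,x_2,\dots)\in E_\fz(\chi')$. The coefficients of $P_l(\chi'+x(u))$ are such germs as well, and at $\chi'=\chi_0$, $x_2=x_3=\dots=0$ they generate $F(\chi_0)$. In both cases $f(\chi';x_1,\ve x_2,\ve^2x_3,\dots)$ lies in $E_\fz(\ve\chi')$ and is the required germ.

Now let $\fz=\fz_C$. In the same way we conjugate $Ce^\chi g(u)$ to $C\exp(\chi+x(u))$. This gives graded homomorphisms $\mathcal P_\fz\to\gr Y(\fg)$, holomorphic in $\chi$ near $0$. At $\chi=0$ the homomorphism is injective and is the identity on $S(\fz)$. Since $\chi\mapsto Ce^\chi$ induces a local isomorphism $\fz/\!/\fz\to G/\!/G$, the image of $E_\fz(\chi)$ is $\gr B(Ce^\chi)$.

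The coefficients of $u^{-k}$ in $P_l(x(u))$, $k>\deg P_l$, are algebraically independent over $S(\fz)$, because the $dP_l$ are linearly independent at a regular $x_1$. So $E_\fz(0)F(X)$ is free with $\rk\fg$ generators in each degree, like $\gr B(C')$ for regular $C'$. By the claim, each graded component of $\gr B(C')$ extends to a bundle over $\wT$. It also follows that $\gr(B(C)\hat F(X))=E_\fz(0)F(X)$.

Suppose that $B_{m-1}=B(C')\cap Y_{m-1}$ has been extended. Then $B_m/B_{m-1}$ is the image of a meromorphic splitting $\gr_mB\to Y_m/B_{m-1}$. If it had a pole along a boundary divisor, the limit of $B_m$ at a general point of that divisor would meet $Y_{m-1}$ in more than $B_{m-1}$. This is excluded by \eqref{ray} and the previous paragraph. Since $\wT$ is smooth, the splitting is holomorphic. The fiber at $(C,X)$ is as stated for a dense set of $X$ by \eqref{ray}, and for all $X$ by continuity.
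\end{proof}

\section{The results}

\begin{thm}\label{A}
Let $V$ be a real $Y(\fg)$-module.
\begin{enumerate}
\item For every $C\in T$, the algebra $B(C)$ has a cyclic vector in $V^{\fn_C}$. Its image in $\End V^{\fn_C}$ is a Frobenius algebra.
\item For every $x\in\wT$, the algebra $B(x)$ has a cyclic vector in $V$.
\end{enumerate}
\end{thm}

\begin{thm}\label{B}
Let $V$ be real and unitary, for instance $V=\bigotimes_lW_{i_l,k_l}(z_l)$ with arbitrary $z_l\in\ii\BR$. For $C\in T_c$, the algebra $B(C)$ has simple spectrum on $V^{\fn_C}$. For $x\in\wT_c$, the algebra $B(x)$ has simple spectrum on $V$. The eigenlines form an unramified covering of $\wT_c$, equivariant under the Weyl group.
\end{thm}

Let $\hat I=I\sqcup\{0\}$, let $\alpha_0$ be minus the highest root, and let $(E_j,h_j,F_j)$ be the $\mathfrak{sl}_2$-triple of $\alpha_j$, $j\in\hat I$. We embed the closed fundamental alcove in $T_c$ by $\chi\mapsto\exp(2\pi\ii\chi)$. Its open faces correspond to the subsets $J\subsetneq\hat I$. On the face $J$, the centralizer $\fz_C=\fg_J$ has simple roots $\alpha_j$, $j\in J$.

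The union of the open alcove and its open walls is contractible, and $\wT_c\to T_c$ is bijective over it. Let $\sE(V)$ be the set of sheets of the covering over this union. On the wall $j$ we have $B(x)=B(C)U(\fh)$. So there $E_j$ and $F_j$ take each eigenline to an eigenline or to zero. As in \cite{HKRW,KMR}, this defines maps $e_j,f_j:\sE(V)\to\sE(V)\sqcup\{0\}$.

For connected $J\subsetneq\hat I$, let $w_J$ be the longest element of the Weyl group of $\fg_J$, and write $w_J\alpha_j=-\alpha_{j^*}$. Take $C$ in the face $J$. The path $C\exp(\ii\ve\rho_J^\vee)$, for small real $\ve$, lifts to $\wT_c$ and joins the alcove to its image under $w_J$. It defines an element $s_J$ of the equivariant fundamental group of $\wT_c$.

\begin{thm}\label{C}
Let $V,V',V''$ be real and unitary.
\begin{enumerate}
\item The set $\sE(V)$ is a normal $\hat\fg$-crystal. For each $J\subsetneq\hat I$, its restriction to $J$ is the crystal of the $\fg_J$-module $V$.
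\item The $s_J$ generate the equivariant fundamental group of $\wT_c$. Each $s_J$ acts on $\sE(V)$ as the partial Sch\"utzenberger involution: it preserves each $J$-component and intertwines $e_j$ with $f_{j^*}$ for $j\in J$.
\item $\sE(V'\otimes V'')\simeq\sE(V')\otimes\sE(V'')\simeq\sE(V'')\otimes\sE(V')$.
\item If $\fg$ is classical or $i$ is cominuscule, then $\sE(W_{i,k}(z))$ is the KR crystal $B^{i,k}$ for all $z\in\ii\BR$.
\end{enumerate}
\end{thm}

\section{Proof of the main Theorems}

\subsection{The total spectrum.}
Fix a real module $V=L(\Phi)$ and a depth $\beta$. A \emph{coset} will mean a coset of $\BZ$ in $\BC$. Call $\bs$ \emph{admissible} if two conditions hold. First, its zeros are simple and lie in pairwise distinct cosets, which contain no zeros or poles of $\Phi$. Second, all $\deg s_i$ exceed a constant depending only on $V$ and $\beta$, which is specified in the proof of Proposition~\ref{generic}. A coset is \emph{special} if it contains a zero or pole of $\Phi$ or a zero of $\bs$.

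Let $\bs$ be admissible, and let $\CS$ be the smooth variety of all pairs $(C,\br)$. Let $\CB$ be the $\BC[\CS]$-algebra generated by the coefficients of the transfer matrices acting on $\mathcal V=\BV_\beta\otimes\BC[\CS]$. Put $\Sigma=\Spec\CB$. The points of $\Sigma$ over $(C,\br)$ are the joint eigenvalues of $B(C)$ on $\BV_\beta$. The algebra $\CB$ is finite and torsion-free over $\BC[\CS]$, so every component of $\Sigma$ maps onto $\CS$. Over $T^{reg}$, a point of $\Sigma$ is determined by $(C,\br,Q)$, where $Q$ now denotes the eigenvalue of the Baxter operators.

For $x\in\BC$ there is the usual factorization $V\simeq V_x(x)\otimes V^x$. Here $V_x$ is a real module as in Section~\ref{real}, and $m_{V^x}$ has no zeros or poles in $x+\BZ$. We apply Section~\ref{real} to $V_x$, with $M$ large. For a simple module $W$ as in that section, Lemma~\ref{poles} gives
\begin{equation}\label{bound}
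\bar t_W(u)\in(u-x)^{v(W)-\nu(m_W)}\,p_W(u)^{-1}\,\CB[u].
\end{equation}
Here $p_W$ is a product of a polynomial in $\BC[u]$ not vanishing at $x$ and of factors $r_j(u+n)$ such that $A_{j,n}^{-1}$ occurs in $\ch W/m_W$.

Given $(C,\br,Q)$, choose a homomorphism $\eta:\Gamma\to\BC((\ve))^\times$ with $\eta(A_{j,n})=\kappa_j(x+n+\ve)$. Define $\theta_x:\BC[\Gamma]\to\BC((\ve))$ by $\theta_x(m)=\eta(m)\,m[Q](x+\ve)$. Then \eqref{TQ} reads
\begin{equation}\label{loc}
\theta_x([W])=\eta(m_W)\,\bar t_W(x+\ve).
\end{equation}

\begin{prop}\label{generic}
The ring $\CB$ is a domain, and $\mathcal V$ has rank one over it.
\end{prop}
\begin{proof}
Let $(C,\br,Q)$ be a very general point of a component $Z$ of $\Sigma$. No root of $Q$ lies in the coset of a zero of $\br$. Otherwise the resultant of some $Q_i(u)$ and $r_j(u+n)$ would vanish on $Z$. This is impossible, because for fixed $\br$ and $C^{\alpha_i}\to0$ the roots of $Q$ tend to special cosets, by Proposition~\ref{baxter}(3).

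Call a coset \emph{occupied} if it contains a root of $Q$, and let $c$ be the number of occupied non-special cosets. Since the point is very general, nearby on $Z$ the roots in a special coset stay fixed and the roots in any other coset move together. So the image of $Z$ in the space of pairs $(C,Q)$ has dimension at most $\dim T+c$. The fiber through our point thus has codimension at most $c$ in the space of all $\br$.

We now fix $(C,Q)$. In each occupied coset $x+\BZ$, formulas \eqref{TQ} and \eqref{bound} impose conditions on jets of $\br$ at points of that coset. Put $o(m)=\ord_xm[Q]$ for $m\in\Gamma$. Looking at the leftmost root of some $Q_i$ in the coset, we find a pair $(i,n)$ with $o(Y_{i,n})<0$.

\emph{A special coset imposes at least one condition.} Different terms of \eqref{TQ} contain different monomials in the $r_j(u+a)^{-1}$. So if \eqref{bound} holds for generic jets, it holds for each term separately. If the coset contains a zero of $\bs$, the highest term for $W=V_i(n)$ gives $o(Y_{i,n})\ge0$, a contradiction. Otherwise use $W=V_x^*$ and $W=L(Y_{i,n}m_{V_x}^k)$, with $k=\mathfrak d(V_i(n))$. By Proposition~\ref{grK}, their monomials $m_{V_x}^{-1}$ and $Y_{i,n}m_{V_x}^k$ have degree exactly $v(W)$. Hence $o\ge0$ on both monomials, which gives the same contradiction.

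\emph{A non-special coset imposes at least $\sum_{i,n}\max(0,-o(Y_{i,n}))$ conditions.} Here each $\bar t_{V_i}(u+n)$ is regular at $x$. Suppose $p=-o(Y_{i,n})>0$. By \eqref{tri}, regularity determines $r_i(u+n+d_i)$ modulo $(u-x)^p$ in terms of jets of the $r_j(u+n'+d_j)$ with $n'>n$. These conditions are triangular, hence independent.

The number and the orders of the jets just used are bounded in terms of $V$ and $\beta$, since $\mathfrak d(V_i(n))=0$ for almost all $n$. We choose the constant in the definition of admissibility so that all these jets can be prescribed independently, and so that $\deg s_i\ge\beta_i$. Then the codimensions coming from different cosets add up, and their sum is at most $c$. So no special coset is occupied, and in each occupied coset the sum above equals $1$. This means that the roots in the coset are simple, belong to a single $Q_i$, and form a string $a,a-2d_i,a-4d_i,\dots$.

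This string has length one. Put $\sigma_n=Y_{i,n}(1+A_{i,n+d_i}^{-1})$. By \ref{facts}(b), $T_{i,n}-\sigma_n$ is a polynomial in the $\sigma_{n'}$, $n'>n$, and the $Y_{j,n'}^{\pm1}$, $j\ne i$. The map $\theta_x$ sends the latter variables to units. By descending induction, all $\theta_x(\sigma_n)$ are regular. So
$$\frac{Q_i(u-2d_i)}{Q_i(u)}\Big(1+\kappa_i(u)^{-1}A_{i,0}[Q](u)^{-1}\Big)=\frac{Q_i(u-2d_i)+f(u)\,Q_i(u+2d_i)}{Q_i(u)}$$
is regular at $a$, where $f$ is regular and nonzero at $a$. Since $Q_i(a+2d_i)\ne0$, we get $Q_i(a-2d_i)\ne0$ and the Bethe equation $\kappa_i(a)A_{i,0}[Q](a)=-1$.

For $(C,Q)$ in a Zariski open set, the Bethe equations prescribe the value of each $r_i$ at the $\beta_i$ roots of $Q_i$. So they define an irreducible variety of dimension $\dim\CS$. We have shown that it contains the very general point of every component. Hence $\Sigma$ is irreducible.

Finally, choose $\beta_i$ zeros $b$ of each $s_i$. By \ref{facts}(c), the $\ell$-weight $\Phi\br\bs^{-1}\prod A_{i,b}^{-1}$ has multiplicity one in $\BV$. By Proposition~\ref{baxter}(3), there is an eigenvalue of multiplicity one over a nonempty open subset of $\CS$. So $\mathcal V$ has length one at the generic point of $\Sigma$. Since $\mathcal V$ is faithful, $\CB\otimes\BC(\CS)$ is a field.
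\end{proof}

From now on we fix an arbitrary $C_0\in T$. Let $\mu=\wt\Phi-\beta$, and let $\theta$ be a joint eigenvalue of $B(C_0)$ on the weight space $V^{\fn_{C_0}}_\mu$. The module $W(\bs,\bs)$ has a trivial quotient. So $\theta$ is a point of $\Sigma$ over $(C_0,\bs)$.

\begin{lem}\label{regular}
The coefficients of the $Q_j$ belong to the local ring $\CB_\theta$. Their values at $\theta$ do not depend on $\bs$.
\end{lem}
\begin{proof}
We first show that they are bounded near $\theta$. Otherwise there is a sequence of points over $T^{reg}$, tending to $\theta$, along which some roots go to infinity and the others converge. The limits of the latter are the roots of a tuple $Q'$ of degree $\beta'<\beta$. Passing to the limit in \eqref{TQ} for generic $u$, we get $\theta=\iota_{Q'}\circ\pi$ on $B(C_0)$. Restrict this to the center of $U(\fz_{C_0})$. It shows that $\mu+\beta-\beta'$ lies in the shifted Weyl orbit of $\mu$ for $\fz_{C_0}$. But $\mu$ is dominant integral for $\fz_{C_0}$, so it is the highest weight in that orbit, a contradiction.

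Bounded rational functions are integral. So the ring $\CB'$ generated by $\CB_\theta$ and the coefficients of the $Q_j$ is finite over $\CB_\theta$. The map $\iota_Q:H\to\CB'/\mathfrak m_\theta\CB'$ is surjective. It sends $h\in\fh$ to $\mu(h)$, and $\pi(b)$ to $\theta(b)$ for $b\in B(C_0)$. By Lemma~\ref{miura}, its image is $\BC$ and the map is determined by $\theta$. Nakayama's lemma gives $\CB'=\CB_\theta$.
\end{proof}

\begin{prop}\label{smooth}
For a suitable admissible $\bs$, the variety $\Sigma$ is smooth at $\theta$.
\end{prop}
\begin{proof}
Let $Q$ be the value at $\theta$ given by Lemma~\ref{regular}. We choose the zeros of $\bs$ outside the cosets occupied by $Q$. A tangent vector to $\Sigma$ at $\theta$ is determined by the variations $(\dot C,\dot\br,\dot Q)$, where $\deg\dot Q_j<\beta_j$. It suffices to show that those with $\dot C=0$ have codimension at least $\sum\beta_j$ among all pairs $(\dot\br,\dot Q)$.

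Consider a coset $x+\BZ$ containing $n_x>0$ roots of $Q$, counted with multiplicity. Take $M$ so large that these roots are far from $x\pm M$. At $\br=\bs$, the maps $\eta$ and $\theta_x$ can be chosen independently of $\bs$, and we take $\nu=\ord\eta$. By \eqref{bound} and \eqref{loc}, Proposition~\ref{jac} applies to $\theta_x$ and gives modules $W_1,\dots,W_N$.

We define three $\BC[[\ve]]$-lattices in $\Hom(\Gamma,\BC((\ve)))$. The first is $L_x^0=\Hom(\Gamma,\BC[[\ve]])$. The second, $L_x^1$, is the sum of $L_x^0$ and the space of all maps
$$\zeta_{\dot Q}:\ Y_{j,n}\mapsto\frac{\dot Q_j}{Q_j}(x+n-d_j+\ve)-\frac{\dot Q_j}{Q_j}(x+n+d_j+\ve).$$
By partial fractions, $\dim L_x^1/L_x^0=n_x$, and $\dot Q\mapsto(\zeta_{\dot Q})_x$ is an isomorphism onto $\bigoplus_xL_x^1/L_x^0$. The third, $L_x$, consists of the $\zeta$ which are regular on the outer variables and satisfy
$$\sum_m\dim(W_a)_m\,\theta_x(m)\,\zeta(m)\in\ve^{v(W_a)}\BC[[\ve]],\qquad a=1,\dots,N.$$
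The determinant of this system of conditions is
$$\ve^{-\sum v(W_a)}\;\theta_x\Big(\det\frac{\partial[W_a]}{\partial Y_b}\Big)\prod_b\theta_x(Y_b).$$
In the product over the inner variables the factors $Q_j$ telescope, so the product has order $\sum\nu(Y_b)$. By Proposition~\ref{jac} the determinant is a unit. Thus $L_x$ and $L_x^0$ have the same covolume, and
\begin{equation}\label{index}
\dim L_x^1/(L_x^1\cap L_x)\ge n_x.
\end{equation}

Let $\mathsf U$ be the space of collections $(\dot\br,\dot Q,(\zeta_x)_x)$, where $\zeta_x\in L_x^0$ and $\zeta_x(A_{j,n})=(\dot r_j/s_j)(x+n+\ve)$ for all $A_{j,n}\in\Gamma$. It surjects onto the space of pairs $(\dot\br,\dot Q)$. Consider the linear map
$$\mathsf U\to\bigoplus_xL_x^1/(L_x^1\cap L_x),\qquad(\dot\br,\dot Q,(\zeta_x))\mapsto(\zeta_{\dot Q}+\zeta_x)_x.$$
It kills every collection lying over a tangent vector. Indeed, $\zeta_x$ is then the logarithmic variation of a possible choice of $\eta$, so $\zeta_{\dot Q}+\zeta_x$ is that of $\theta_x$. Formulas \eqref{bound} and \eqref{loc} hold over $\CB_\theta$, hence over the dual numbers. They show that $\zeta_{\dot Q}+\zeta_x\in L_x$.

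The map is surjective if the $\deg s_j$ are large. Choose $p$ with $\ve^pL_x^0\subset L_x$ for all $x$; it does not depend on $\bs$. Given elements of the $L_x^1$, we first match them modulo $L_x^0$ by a choice of $\dot Q$. We then choose $\dot\br$ by interpolation, to match the values of the remainders on the $A_{j,n}$ modulo $\ve^p$. Since the $A_{j,n}$ are part of a basis of $\Gamma$, the $\zeta_x$ can be chosen to match the remainders modulo $\ve^pL_x^0$. By \eqref{index}, the required codimension is at least $\sum n_x=\sum\beta_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}.}
Take $\bs$ as in Proposition~\ref{smooth}. Since $\mathcal V$ is free over $\BC[\CS]$, its localization $\mathcal V_\theta$ is a maximal Cohen--Macaulay module over the regular local ring $\CB_\theta$. It is free by the Auslander--Buchsbaum formula, and it has rank one by Proposition~\ref{generic}. Specializing to $(C_0,\bs)$, we see that the generalized $\theta$-eigenspace in $\BV_\beta$ is a cyclic $B(C_0)$-module. It surjects onto the generalized $\theta$-eigenspace in $V_\mu$, and hence onto that in the direct summand $V_\mu^{\fn_{C_0}}$. Different weights $\mu$ are separated by the center of $U(\fz_{C_0})$. So each generalized eigenspace in $V^{\fn_{C_0}}$ is cyclic, and therefore so is their sum.

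Consider the linear anti-automorphism of $Y(\fg)$ which exchanges $x_i^\pm(u)$ and fixes $H$. It reverses the coproduct, so it fixes $\CR$ by uniqueness. Each simple module is self-dual with respect to it. Hence it fixes every $t_W(u)$, and the $B(C)$-module $V^{\fn_C}$ is self-dual. A finite-dimensional commutative algebra with a faithful cyclic self-dual module is Frobenius. This proves (1).

For (2), write $V=\bigoplus_\mu V_\mu^{\fn_C}\otimes U_\mu$, with $U_\mu$ the simple $\fz_C$-module of highest weight $\mu$. The algebra $B(C)$ separates the summands and is cyclic on their first factors. The algebra $\hat F(X)$ is cyclic on the second factors. It remains to apply Proposition~\ref{limit}. \qed

\subsection{Proof of Theorem~\ref{B}.}
The tensor products in the statement are real and unitary by Proposition~\ref{unitary}. By \eqref{star} and continuity, the algebras in question are stable under $*$. So they act semisimply, and by Theorem~\ref{A} their spectrum is simple. The eigenlines vary continuously by Proposition~\ref{limit}. The normalizer of $T$ permutes them, and $T$ fixes them. \qed

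\subsection{Proof of Theorem~\ref{C}.}
(1) Take $C$ in the face $J$. By Theorem~\ref{B}, the eigenspaces of $B(C)$ are simple $\fg_J$-modules $U$. Let $\chi\in\fh_\BR$ be dominant for $\fg_J$ and lie on at most one of its walls. The paths $C\exp(\ii\ve\chi)$, for small $\ve\ge0$, lift to $\wT_c$ continuously in $\chi$. Transport along them identifies $\sE(V)$ with the union over $U$ of the sets of eigenlines of $\hat F(\chi)$ in $U$. The operators $e_j,f_j$ become the action of $E_j,F_j$ for $\chi$ on the wall $j$. By \cite[Theorem 12.3]{HKRW}, these operators make the eigenlines in $U$ into the crystal of $U$.

(2) The Weyl group acts simply transitively on the alcoves of $T_c$, which are contractible. Any path in $\wT_c$ can be deformed so that it crosses the boundary divisors at general points. The parts of these divisors adjacent to the fundamental alcove are connected, and are indexed by the connected $J\subsetneq\hat I$. So the $s_J$ generate. The midpoint of the path defining $s_J$ is fixed by $w_J$. The element $s_J$ acts on the fiber there by a representative of $w_J$ in the centralizer of $C$. This representative preserves each $U$. It preserves the projectivized dominant chamber of $\fg_J$, takes the wall $j$ to the wall $j^*$, and conjugates $\BC E_j$ to $\BC F_{j^*}$. This proves the claim.

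(3) By Proposition~\ref{unitary} and Theorem~\ref{B}, the eigenlines in $V'(\ii t)\otimes V''$ form a covering of $\wT_c\times\BR$. So their crystal does not depend on $t\in\BR$. Fix $u$ with large real part. As $t\to\infty$, the normalized transfer matrices at $u+\ii t$ and at $u$ tend to those of $V'$ and of $V''$, respectively. Over the open alcove this gives a bijection $\sE(V'\otimes V'')\to\sE(V')\times\sE(V'')$.

To compute $e_j$ and $f_j$, take $C_0$ on the wall $j$ and put $C=C_0\exp(\ii\ve h_j)$, $\ve\ge0$. For $\ve>0$ the algebra $B(C)$ contains
$$K=J(h_j)+c\sum_{\alpha>0}\alpha(h_j)\,\frac{C^\alpha+1}{C^\alpha-1}\,\Omega_\alpha,$$
where $c$ is a nonzero real constant independent of $j$ \cite[Section 1.7.1]{IR3}. Use polar coordinates $\ve=\varrho\cos\varphi$, $1/t=\varrho\sin\varphi$, with $0\le\varphi\le\pi/2$. The operator $-\ii\varrho\sin\varphi\cos\varphi\,K$ extends continuously to the closed rectangle of the pairs $(\varrho,\varphi)$ with small $\varrho\ge0$. At $\varrho=0$ it equals
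$$K_\varphi=\cos\varphi\;h_j\otimes1-2c\sin\varphi\;\Delta(\Omega_{\alpha_j}).$$
At $\varrho=0$ the joint eigenspaces of the transfer matrices are products $U'\otimes U''$ of simple $\mathfrak{sl}_2$-modules. On a weight space of such a product, $K_0$ is diagonal with distinct entries. For $\varphi>0$, $K_\varphi$ is a symmetric tridiagonal matrix with nonzero off-diagonal entries. So its spectrum is simple, and the covering extends over the closed rectangle.

At $\varphi=0$ the eigenlines are products of weight lines. At $\varphi=\pi/2$ they are the weight lines of the simple summands of $U'\otimes U''$, and $e_j,f_j$ act on them through $\Delta(E_j),\Delta(F_j)$. Transport in $\varphi$ preserves the order of the eigenvalues of $K_\varphi$. So in each weight space the dimension of the summand is a strictly monotone function of the weight in $U'$. This property characterizes the tensor product rule for $\mathfrak{sl}_2$-crystals, the order of the factors being given by the direction of monotonicity. The direction depends only on the sign of $c$, and it is reversed if we let $t\to-\infty$ instead. This gives both isomorphisms.

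(4) Since $B(C)$ is stable under shifts, we may take $z=0$. The crystals $\sE(W_{i,k})$ and $B^{i,k}$ are normal and have the same character. So they are isomorphic over each $J\subsetneq\hat I$. In types $B$, $C$, $D$ at non-cominuscule nodes, these decompositions determine the affine crystal \cite[Theorems 5.1, 5.3, 5.7]{FOS}.

If $i$ is cominuscule, then $W_{i,k}$ is the simple $\fg$-module of highest weight $k\omega_i$. Its restriction to the Levi subalgebra of $I\setminus\{i\}$ is multiplicity free \cite{Li}. Hence the weight-preserving isomorphisms over $\hat I\setminus\{0\}$ and over $\hat I\setminus\{i\}$ coincide, and they give an isomorphism of affine crystals. \qed

\end{document}
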